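\documentclass[12pt]{amsart}
\usepackage{amssymb,amsthm}
\usepackage{a4wide}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Z}{{\mathbb Z}}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{conjecture}[equation]{Conjecture}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\begin{document}

\title[On the Milnor conjecture]{On the Milnor conjecture in dimensions four and five}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Milnor conjectured that a complete manifold with nonnegative Ricci
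curvature has a finitely generated fundamental group. This holds in
dimensions up to three and fails in dimensions six and higher. We give
counterexamples in dimensions four and five. In each dimension $n \ge 5$,
the group can be taken to be $\Q$ and the universal cover to be $\R^n$.
\end{abstract}

\maketitle

\section{Introduction} \label{sect1}

Let $M$ be a connected $n$-manifold that carries a complete metric with
$\Ric \ge 0$. Milnor showed in 1968 that the finitely generated subgroups
of $\pi_1(M)$ have polynomial growth, and he proposed the following
\cite{Milnor (1968)}.

\begin{conjecture} \label{conj}
The group $\pi_1(M)$ is finitely generated.
\end{conjecture}

For $n=2$ this goes back to Cohn-Vossen \cite{Cohn-Vossen (1935)}. For
$n=3$ it is due to Schoen-Yau \cite{Schoen-Yau (1982)} when $\Ric > 0$ and
to Liu \cite{Liu (2013)} in general; see also \cite{Pan (2020)}. It holds
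in any dimension if $M$ has Euclidean volume growth
\cite{Anderson (1990),Li (1986)} or small linear diameter growth
\cite{Sormani (2000)}. It holds in dimension four if the universal cover
has Euclidean volume growth \cite{Huang-Huang (2025)}. Wilking reduced the
conjecture to the case of abelian groups \cite{Wilking (2000)}.

Bru\`e, Naber and Semola found counterexamples, first for $n=7$
\cite{BNS (2025)} and then for $n=6$ \cite{BNS (2023)}. Their fundamental
groups are subgroups of $\Q/\Z$. They left open the dimensions four and
five, which we settle here.

\begin{theorem} \label{thm4}
There is a complete Riemannian $4$-manifold with positive Ricci curvature
whose fundamental group is $\Z[\frac12]/\Z$.
\end{theorem}

\begin{theorem} \label{thm5}
Let $\Gamma$ be a subgroup of $\Q$, or of $\Q/\Z$, that is not finitely
generated. For each $n \ge 5$ there is a complete Riemannian $n$-manifold
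$M$ with positive Ricci curvature and $\pi_1(M) \cong \Gamma$. If
$\Gamma \subset \Q$ then the universal cover of $M$ can be taken to be
diffeomorphic to $\R^n$.
\end{theorem}

\begin{corollary} \label{cor}
Conjecture \ref{conj} holds in dimension $n$ if and only if $n \le 3$.
\end{corollary}

Theorem \ref{thm5} also shows that the conjecture is not rescued by
assuming that $\pi_1(M)$ is torsion-free, or that $M$ is aspherical. We do
not know of earlier examples of either kind, in any dimension. When
$\Gamma = \Z[\frac12]$, our manifold is a higher dimensional version of the
complement of the dyadic solenoid, which was discussed as a possible source
of counterexamples in \cite{Shen-Sormani (2008)}.

Here is an informal account of the construction. It resembles the picture
behind Lott's noncollapsing theorem for three dimensional Ricci flows
\cite[Section 3]{Lott (2024)}. Lott follows a single loop through
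increasing scales, until it meets a solid torus that is a quotient by a
screw motion. His decisive observation is that with bounded curvature, the
meridian of such a solid torus has a definite length, however short the
core may be. (A related rigidity of screw quotients is used in
\cite{Li-Sun (2024)}.)

We too follow one loop outward through a sequence of screw quotients, and
compare the length $F$ of a meridian with the length $\ell$ of the core.
Letting the screw angle $\theta$ vary costs
$\frac12 (F/\ell)^2 |d\theta|^2$ in Ricci curvature. Thus a long meridian
locks the angle in place. With only a lower Ricci bound, however, we can
concentrate positive curvature along the axis and reverse the conclusion
of Lott's lemma. We use short meridians for two purposes. The first is to
place the manifold built so far along a curve that winds $m$ times around
a larger screw quotient. This gives our loop an $m$-th root, and leaves a
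screw angle of $2\pi/m$. The second is to turn that angle back to zero, so
that the process can be repeated. The model and the comparison
of lengths have counterparts in \cite{Lott (2024)}, but we do not use its theorems or the
Ricci flow.

The plan of alternately adjoining a root and untwisting the group action
is due to Bru\`e-Naber-Semola. They work with the cross-sections
$S^3 \times S^3$ and $S^3 \times S^2$, and use the curvature of one sphere
to reopen the cone over the other until it is almost Euclidean. Our
cross-section is $S^d \times S^1$, with $d = n-2$, and we never return to an
almost Euclidean cone. What makes this possible is the next proposition,
in which $a$ can be arbitrarily small.

Throughout, the boundary components of a cobordism are labelled
{\em inner} or {\em outer}. The unit normal $\nu$ points into the cobordism
along the inner boundary, and out of it along the outer boundary. The shape
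operator is $S = \nabla \nu$. An inequality between $S$ and a number refers
to all of the eigenvalues of $S$. Let $R_\theta$ denote rotation by
$\theta$ in the $(x_1,x_2)$-plane of $\R^{d+1}$.

\begin{proposition} \label{block}
Suppose that $d = m = 2$, or that $d \ge 3$ and $m \ge 2$. Let $g$ be a
metric on $S^d$ that is joined to the round metric by a smooth path of
metrics with $\Ric > 0$, and let $a > 0$. Then there is a domain
$N \subset \R^{d+1}$, obtained from a closed ball by removing $m$ open balls
that are cyclically permuted by $\rho = R_{2\pi/m}$, and a $\rho$-invariant
metric on $N$ with $\Ric > 0$, so that \\
a. Each inner boundary sphere has the metric $g$, and $S < a$ there. \\
b. The outer boundary sphere is round, and $S > 0$ there.
\end{proposition}

Proposition \ref{block} is modelled on the ambient space and the necks in
Perelman's construction of $4$-manifolds with positive Ricci curvature and
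large Betti numbers \cite{Perelman (1997)}. The untwisting in dimension
four rests on the familiar effect of making the fibers of a sphere bundle
small \cite{Nash (1979)}. In higher dimensions it uses shrinking circles,
as in Nabonnand's example \cite{Nabonnand (1980)}.

Section \ref{sect2} collects three ways of modifying a metric with positive
Ricci curvature. Proposition \ref{block} is proved in Section \ref{sect3}.
The screw angle is removed in Section \ref{sect4}. The pieces are assembled
in Sections \ref{sect5} and \ref{sect6}.

\section{Gluing, necks and short meridians} \label{sect2}

This section supplies the tools for the construction. The first two lemmas
are known. We prove them because we need their equivariant forms. The third
lemma shortens the orbits of a circle action while controlling the Ricci
curvature.

For a metric $dr^2 + g_r$ on the product of an interval with a manifold
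$X$, the shape operator of a slice is
$S = \frac12 g_r^{-1} \partial_r g_r$, and
\begin{align} \label{slice}
\Ric(\partial_r, \partial_r) & = - \tr \partial_r S - \tr S^2, \\
\Ric(\partial_r, \cdot) \big|_{TX} & = \dv S - d \tr S, \notag \\
\Ric \big|_{TX} & = \Ric(g_r) - \partial_r S - (\tr S) S. \notag
\end{align}
In the last line, symmetric forms are identified with endomorphisms using
$g_r$. The following lemma is due to Perelman \cite{Perelman (1997)}.

\begin{lemma} \label{glue}
Let $M_-$ and $M_+$ be compact manifolds with $\Ric > 0$. Identify an outer
boundary component of $M_-$ isometrically with an inner boundary component
of $M_+$, and call it $X$. Suppose that $S_- - S_+$ is positive definite on
$X$. Then $M_- \cup_X M_+$ has a smooth metric with $\Ric > 0$ that equals
the given metrics outside of an arbitrarily small neighborhood of $X$. A
finite group of isometries of the union that preserves $M_\pm$ and $X$ also
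preserves the new metric.
\end{lemma}
\begin{proof}
In normal coordinates, write the continuous metric on the union as
$dr^2 + g_r$ for $|r| < r_0$. At $r = 0$, the derivative $\partial_r g_r$
drops by a positive definite form $J$. Let $\chi$ be a smooth probability
density that is positive on $(-1,1)$ and zero elsewhere. Let $g_r^\epsilon$
be the convolution in $r$ of $g_r$ with
$\chi_\epsilon(r) = \epsilon^{-1} \chi(r/\epsilon)$.

As $\epsilon \rightarrow 0$, we have $g_r^\epsilon \rightarrow g_r$
uniformly, along with all derivatives in the $X$-directions. The tensor
$\partial_r g_r^\epsilon$ and its $X$-derivatives stay bounded. Furthermore,
$\partial_r^2 g_r^\epsilon + \chi_\epsilon J$ is the convolution of
$\chi_\epsilon$ with the bounded tensor that equals $\partial_r^2 g_r$ for
$r \neq 0$. By (\ref{slice}),
\begin{equation} \label{gluericci}
\Ric(dr^2 + g_r^\epsilon) =
\frac12 \chi_\epsilon(r) \left( J + (\tr_{g_r^\epsilon} J) \, dr^2 \right)
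+ E_\epsilon,
\end{equation}
with $E_\epsilon$ uniformly bounded.

Fix a small $\delta > 0$. If $\pm r \ge (1-\delta) \epsilon$ then the
convolution samples $M_\pm$, apart from a mass $O(\delta)$. There
$E_\epsilon$ differs from the Ricci tensor of $M_\pm$ by
$O(\delta + \epsilon)$, so (\ref{gluericci}) is positive. If
$|r| \le (1-\delta)\epsilon$ then the first term of (\ref{gluericci})
dominates for small $\epsilon$. Finally, use a fixed cutoff function of $r$
to pass from $g_r^\epsilon$ to $g_r$ on $r_0/4 \le |r| \le r_0/2$, where the
convergence is smooth. Every step commutes with isometries.
\end{proof}

The next lemma says that the link of a cone can be slowly deformed, as long
as its volume is held fixed. It is a version of the necks of Perelman
\cite{Perelman (1997)} and Colding-Naber \cite{Colding-Naber (2013)}. Its
conclusion is invariant under rescaling of the neck.

\begin{lemma} \label{neck}
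Let $\{g_s\}_{s \in [0,1]}$ be a smooth path of metrics on $S^d$, $d \ge 2$.
Let $c(s) > 0$ be such that
\begin{equation} \label{neckhyp}
c(s)^d \vol(g_s) \text{ is constant}, \qquad
\Ric(g_s) > (d-1) c(s)^2 g_s.
\end{equation}
Given $\delta > 0$, there is a metric on $[0,1] \times S^d$ with
$\Ric > 0$ and the following boundary behavior. For $i = 0$ (inner) and
$i=1$ (outer), the metric on $\{i\} \times S^d$ is $L_i^2 g_i$ for some
$L_i > 0$, and $c(i) - \delta < L_i S < c(i) + \delta$ there. The metric is
invariant under any finite group that preserves all of the $g_s$'s.
\end{lemma}
\begin{proof}
Put $k_s = c(s)^2 g_s$. As $\vol(k_s)$ is constant, there is a unique
$\psi_s$ of mean zero with
$\triangle_{k_s} \psi_s = - \frac12 \tr_{k_s} \partial_s k_s$. Pulling back
by the flow of $\nabla \psi_s$ makes the volume form of $k_s$ independent of
$s$. This isotopy is equivariant, and can be undone at the end by a
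diffeomorphism of the cylinder. So we may assume that
$P_s = \frac12 k_s^{-1} \partial_s k_s$ is traceless. Choose $\tau > 0$ with
$\Ric(k_s) \ge (d-1+\tau) k_s$ for all $s$.

For small $\epsilon > 0$, put $\alpha = \epsilon^{3/2}$ and consider
\begin{equation}
dr^2 + r^{2 - 2\alpha} k_{\epsilon \log r}, \qquad
1 \le r \le e^{1/\epsilon}.
\end{equation}
Here $1 \le r^\alpha \le e^{\sqrt{\epsilon}}$ and
$S = r^{-1} \left( (1-\alpha) I + \epsilon P_{\epsilon \log r} \right)$. For
a unit vector $v$ tangent to $S^d$, equation (\ref{slice}) gives
\begin{align}
r^2 \Ric(\partial_r, \partial_r) & = d \alpha (1-\alpha) + O(\epsilon^2), \\
r^2 \Ric(\partial_r, v) & = O(\epsilon), \notag \\
r^2 \Ric(v,v) & \ge \tau - O(\epsilon). \notag
\end{align}
Since $\epsilon^2 = o(\alpha)$, the Ricci tensor is positive for small
$\epsilon$. At either end we have $L_i = c(i) r^{1-\alpha}$, so
$L_i S \rightarrow c(i) I$ as $\epsilon \rightarrow 0$.
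\end{proof}

We now turn to screw quotients. Let $F > 0$, $\ell > 0$ and $\theta$ be
functions on a Riemannian manifold $(B, g_B)$. Consider
\begin{equation} \label{screw}
g_B + F^2 (d\phi + \theta \, dt)^2 + \ell^2 dt^2, \qquad
\phi \in \R/2\pi\Z, \quad t \in S^1 = \R/\Z.
\end{equation}
Put $e_\phi = F^{-1} \partial_\phi$,
$e_t = \ell^{-1}(\partial_t - \theta \partial_\phi)$ and
$\omega = (F/\ell) \, d\theta$. With all derivatives taken on $B$, the
submersion formulas give
\begin{align} \label{ricci}
\Ric \big|_{TB} & = \Ric_B - \frac{\Hess F}{F} - \frac{\Hess \ell}{\ell}
- \frac12 \, \omega \otimes \omega, \\
\Ric(e_\phi, e_\phi) & = - \frac{\triangle F}{F}
- \frac{\langle \nabla F, \nabla \ell \rangle}{F \ell}
+ \frac12 |\omega|^2, \notag \\
\Ric(e_t, e_t) & = - \frac{\triangle \ell}{\ell}
- \frac{\langle \nabla F, \nabla \ell \rangle}{F \ell}
- \frac12 |\omega|^2, \notag \\
\Ric(e_\phi, e_t) & = - \frac{1}{2F^2} \dv (F^2 \omega). \notag
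\end{align}
The remaining components vanish, since $(\phi, t) \mapsto (-\phi, -t)$ is an
isometry. Taking $\ell$ and $\theta$ constant, one recovers the formulas for
a warped product with a single circle.

\begin{lemma} \label{thin}
Suppose that a Riemannian manifold has an isometric circle action, and that
off the fixed point set its metric has the form $g_B + f^2 d\phi^2$. Let
$\sigma$ be a smooth positive invariant function and let $\eta \in (0,1)$.
Put
\begin{equation} \label{F}
F = f \left( 1 + \frac{f^2}{\sigma^2} \right)^{-\eta/2}, \qquad
q = 1 - \frac{\eta f^2}{\sigma^2 + f^2} \in [1-\eta, 1].
\end{equation}
Then $g_B + F^2 d\phi^2$ extends to a smooth metric over the fixed point
set. Moreover, $F \le \sigma^\eta f^{1-\eta}$ and
\begin{equation} \label{concave}
\frac{dF}{F} = q \, \frac{df}{f} + (1-q) \, \frac{d\sigma}{\sigma}, \qquad
\frac{\Hess F}{F} \le q \, \frac{\Hess f}{f}
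+ (1-q) \, \frac{\Hess \sigma}{\sigma}.
\end{equation}
\end{lemma}
\begin{proof}
The function $f^2 = |\partial_\phi|^2$ is smooth, as is the form
$\xi = f^2 d\phi$ dual to $\partial_\phi$. The new metric differs from the
old one by
$f^{-2} \left( (1 + f^2/\sigma^2)^{-\eta} - 1 \right) \xi \otimes \xi$, which
is smooth and vanishes on the fixed point set. The upper bound on $F$ is
clear.

Put $y = \log(f/\sigma)$. Then $\log F = \log \sigma + \psi(y)$ for a
function $\psi$ with $\psi^\prime = q$ and $\psi^{\prime \prime} \le 0$.
Differentiating once gives the first part of (\ref{concave}).
Differentiating again gives
\begin{equation}
\frac{\Hess F}{F} = q \, \frac{\Hess f}{f}
+ (1-q) \, \frac{\Hess \sigma}{\sigma}
+ \left( \psi^{\prime \prime} - q(1-q) \right) dy \otimes dy,
\end{equation}
and the last term is nonpositive.
\end{proof}

Our lower Ricci bounds will be computed off the fixed point set. They
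extend over it by continuity.

Choose a coordinate plane in $\R^{d+1}$, with polar coordinates $(z, \phi)$.
The unit round metric on $S^d$ is $g_{S^d} = g_D + z^2 d\phi^2$, where
$(D, g_D)$ is a unit hemisphere of dimension $d-1$ and $\Hess z = - z g_D$.
For $K \ge 0$, put
\begin{equation} \label{gamma}
\gamma_{\eta,K} = g_D + z^2 (1 + K z^2)^{-\eta} d\phi^2.
\end{equation}
This is a smooth family of metrics on $S^d$, which is round when $K = 0$.
Its volume decreases to zero as $K \rightarrow \infty$. By (\ref{ricci})
and (\ref{concave}) with $\sigma$ constant, its Ricci curvature is at least
$d-2+q$ along $D$ and at least $q(d-1)$ along the circle. Hence
\begin{equation} \label{gammaricci}
\Ric(\gamma_{\eta,K}) \ge (1-\eta)(d-1) \, \gamma_{\eta,K}
\qquad \text{for all } K \ge 0.
\end{equation}

\section{Adjoining a root of the core loop} \label{sect3}

We now prove Proposition \ref{block}. We take a convex ball in the round
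$S^{d+1}$, shorten the circles around an axis, and cut $m$ holes centered on
the axis. The boundaries of the holes have very small volume, which allows
Lemma \ref{neck} to join them to very sharp cones. We then form the mapping
torus of the result.

\begin{proof}[Proof of Proposition \ref{block}]
Identify a closed ball of radius one in the unit sphere $S^{d+1}$ with the
unit ball of $\R^{d+1}$, using normal coordinates. In this proof, $\phi$ is
the angle in the $(x_d, x_{d+1})$-plane. If $d \ge 3$ then $\rho$ preserves
$\partial_\phi$. If $d = m = 2$ then $\rho(x_1,x_2,x_3) = (-x_1,-x_2,x_3)$,
so $\rho$ sends $\partial_\phi$ to $- \partial_\phi$. In both cases, the $m$
points $p_i = \rho^i(\frac12, 0, \ldots, 0)$ are distinct zeros of
$\partial_\phi$.

Choose $r_1 > 0$ so that the closed spherical balls of radius $r_1$ around
the $p_i$'s are disjoint and lie in the interior of the large ball. Let
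$N_0$ be the complement of their interiors in the large ball. Choose
$\eta \in (0,1)$ and $c_1$ with
\begin{equation} \label{c1}
\cos r_1 < c_1 < \sqrt{1-\eta}.
\end{equation}
Give $N_0$ the restriction of the metric (\ref{gamma}) on $S^{d+1}$, with
$K$ to be chosen. It is $\rho$-invariant, and has $\Ric > 0$ by
(\ref{gammaricci}). In spherical polar coordinates around any zero of
$\partial_\phi$, it is
\begin{equation} \label{polar}
dr^2 + \sin^2 r \; \gamma_{\eta, K \sin^2 r}.
\end{equation}
The principal curvatures of the sphere of radius $r < \pi/2$ are $\cot r$
and $q \cot r$. Thus
\begin{equation} \label{polarshape}
(1-\eta) \cos r \le (\sin r) S \le \cos r.
\end{equation}

We first attach necks to the holes. Put $K_1 = K \sin^2 r_1$. Let $g_s$
follow the given path from $g$ to the round metric, and then the path
$\gamma_{\eta,K^\prime}$ with $K^\prime$ increasing from $0$ to $K_1$. We
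parametrize it so that it is smooth in $s \in [0,1]$. Define
\begin{equation}
c(s) = c_1 \left( \frac{\vol(\gamma_{\eta,K_1})}{\vol(g_s)} \right)^{1/d}.
\end{equation}
On the second part of the path we have $c(s) \le c_1$, so (\ref{neckhyp})
follows from (\ref{gammaricci}) and (\ref{c1}). The first part is a compact
family of metrics with $\Ric > 0$ that does not depend on $K$. On it,
$c(s) \rightarrow 0$ uniformly as $K \rightarrow \infty$. Fix $K$ so large
that (\ref{neckhyp}) holds there too, and $c(0) < a$.

Apply Lemma \ref{neck} with $\delta < \min(a - c(0), c_1 - \cos r_1)$, and
scale the neck so that $L_1 = \sin r_1$. By (\ref{polar}), its outer
boundary is isometric to the boundary of a hole. By (\ref{polarshape}), the
hypothesis of Lemma \ref{glue} holds, with the neck as $M_-$. Glue the neck
into one hole, and use $\rho$ to copy the result to the other holes. Each
new inner boundary has the metric $L_0^2 g$ and satisfies $L_0 S < a$.

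Next, we make the outer boundary round. Use the $\rho$-invariant path
$\gamma_{\eta, (1-s) K \sin^2 1}$. Choose a function $\widehat{c}(s)$ that
satisfies (\ref{neckhyp}) for this path, and is so small that
$2\widehat{c}(0) < (1-\eta) \cos 1$. Apply Lemma \ref{neck} with
$\delta < \min(\widehat{c}(0), \widehat{c}(1))$, and scale the neck so that
its inner boundary matches the outer boundary of $N_0$. By
(\ref{polarshape}) with $r=1$, Lemma \ref{glue} attaches it equivariantly,
this time as $M_+$. The new outer boundary is round and has $S > 0$.

Attaching these collars does not change the equivariant diffeomorphism type
of $N_0$. Dividing all lengths by $L_0$ completes the proof.
\end{proof}

From here on, $(z,\phi)$ are polar coordinates in the $(x_1,x_2)$-plane. For
constants $h, \ell > 0$ and $\theta \in \R$, define a metric on
$S^d \times S^1$ by
\begin{equation} \label{G}
G(h,\ell,\theta) =
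h^2 \left( g_D + z^2 (d\phi + \theta \, dt)^2 \right) + \ell^2 dt^2.
\end{equation}
The map $(x,t) \mapsto (R_{\theta t} x, t)$ identifies it with the quotient
of $(S^d \times \R, h^2 g_{S^d} + \ell^2 dt^2)$ by the screw motion
$(x,t) \mapsto (R_\theta x, t+1)$. It is a Riemannian product when
$\theta = 0$.

On each boundary $S^d \times S^1$ that occurs below, the shape operator
preserves $TS^d$ and its orthogonal line. We write $A$ for its restriction
to $TS^d$, and $\kappa$ for its eigenvalue on the orthogonal line.

Let $N$ be as in Proposition \ref{block}, and let $h$ be the radius of its
outer boundary. Let $W$ be the quotient of $N \times \R$ by
$(x,t) \mapsto (\rho x, t+1)$. Since $\rho$ has order $m$ and permutes the
holes cyclically, the inner boundary of $W$ is a single copy of
$S^d \times \R/m\Z$. We identify it with $S^d \times S^1$ by rescaling $t$.
As $N$ is simply connected, $\pi_1(W) = \Z$. The circle of the outer
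boundary represents a generator, and the circle of the inner boundary
represents $m$ times that generator.

\begin{corollary} \label{root}
Given $\mu > 0$, $\ell > 0$ and a choice of sign, $W$ has a metric with
$\Ric > 0$ so that \\
a. The inner boundary metric is $g + \ell^2 dt^2$, and the outer one is
$G(h, \ell^\prime, 2\pi/m)$ for some $\ell^\prime > 0$. \\
b. On both boundary components, $A$ is the shape operator of $\partial N$,
and $0 < \pm \kappa < \mu$. \\
c. The function $\kappa$ does not depend on $\ell$.
\end{corollary}
\begin{proof}
Let $v$ be the harmonic function on $N$ that is $0$ on the inner boundary
and $1$ on the outer boundary. By the Hopf lemma, $\partial_\nu v > 0$ on all
of $\partial N$. Let $w$ solve $\triangle w = -1$ with zero boundary values.
Both functions are $\rho$-invariant. Fix $\Lambda$ with
$\Lambda \partial_\nu v > |\partial_\nu w|$ on $\partial N$, and put
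$u = 1 + \epsilon (w \pm \Lambda v)$. Give $W$ the metric
\begin{equation}
g_N + (\ell/m)^2 u^2 dt^2.
\end{equation}
Its Ricci tensor has the blocks $\Ric_N - u^{-1} \Hess u$ and
$- u^{-1} \triangle u = \epsilon/u$, which are positive for small
$\epsilon > 0$. The function $u$ is one on the inner boundary and is
constant on the outer boundary. Finally, $\kappa = u^{-1} \partial_\nu u$
has the required sign and is $O(\epsilon)$. The choice of $\epsilon$ does
not involve $\ell$.
\end{proof}

\section{Removing the screw angle} \label{sect4}

Corollary \ref{root} takes a product boundary to one with a nonzero screw
angle. In this section we return to a product. By (\ref{ricci}), we should
first make $F/\ell$ small. When $d=2$ we let the core grow, which calls for
$\kappa > 0$ at the start. When $d \ge 3$ we shrink the meridians instead,
and this can be done with $\kappa < 0$.

Fix a smooth function $\chi : \R \rightarrow [0,1]$ that is one on
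$(-\infty, 1]$ and zero on $[2, \infty)$. By the {\em width} of a cobordism
we mean the distance between its inner and outer boundaries.

\begin{proposition} \label{untwist4}
Given $h, \ell_0, \lambda > 0$ and $\theta_0 \in \R$, there is a metric on
$[0,1] \times S^2 \times S^1$ with $\Ric > 0$, of arbitrarily large width, so
that \\
a. The inner boundary has the metric $G(h, \ell_0, \theta_0)$, and
$S < \lambda$ there. \\
b. The outer boundary has the metric $G(h_1, \ell_1, 0)$ for some $h_1$ and
$\ell_1$, and $S > 0$ there.
\end{proposition}
\begin{proof}
Fix $r_0 > 1/\lambda$. For $R > r_0$, consider
$dr^2 + G(h, \ell(r), \theta(r))$ on $r_0 \le r \le 3R$, where
\begin{equation}
\ell(r) = \ell_0 \sqrt{r/r_0}, \qquad \theta(r) = \theta_0 \, \chi(r/R).
\end{equation}
This is (\ref{screw}) with the flat base $g_B = dr^2 + h^2 g_D$ and with
$F = hz$. If $e$ is a unit vector tangent to $D$ then (\ref{ricci}) gives
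\begin{align}
\Ric(\partial_r, \partial_r) = \Ric(e_t, e_t)
& = \frac{1}{4r^2} - \frac12 |\omega|^2, \\
\Ric(e,e) = \frac{1}{h^2}, \qquad
\Ric(e_\phi, e_\phi) & = \frac{1}{h^2} + \frac12 |\omega|^2. \notag
\end{align}
The only off-diagonal term is
$\Ric(e_\phi, e_t) = - \frac12 hz \, (\theta^\prime/\ell)^\prime$. This term
and $\omega$ are supported in $R \le r \le 2R$, where they are
$O(R^{-5/2})$ and $O(R^{-3/2})$, respectively. Hence $\Ric > 0$ for all
large $R$.

At both ends, $A = 0$ and $\kappa = \frac{1}{2r} \in (0, \lambda)$. With $R$
fixed, replace $h$ by $h + \epsilon (r - r_0)$. For small $\epsilon > 0$ we
still have $\Ric > 0$, and now $0 < A < \lambda$ at both ends.
\end{proof}

Now suppose that $d \ge 3$. We call an outer boundary $S^d \times S^1$
{\em admissible} if the following holds, after the ambient metric is
multiplied by a suitable constant. The boundary metric is a product
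$g + \ell^2 dt^2$, where $g$ is a constant multiple of some
$\gamma_{\eta,K}$, and
\begin{equation} \label{admissible}
\Ric(g) \ge (d-1) g, \qquad A > \frac34, \qquad \kappa > - \frac{1}{10}.
\end{equation}
By (\ref{gammaricci}), such a metric $g$ satisfies the hypothesis of
Proposition \ref{block}. In the next statement, it is important that $\mu$
does not depend on $\ell_0$.

\begin{proposition} \label{untwist5}
Given $d \ge 3$ and $h, \lambda > 0$, there is some $\mu > 0$ for which the
following holds. For any $\ell_0 > 0$ and $\theta_0 \in \R$, there is a
metric on $[0,1] \times S^d \times S^1$ with $\Ric > 0$, of arbitrarily large
width, so that \\
a. The inner boundary has the metric $G(h, \ell_0, \theta_0)$, with
$A < \lambda$ and $\kappa = - \mu$. \\
b. The outer boundary is admissible.
\end{proposition}
\begin{proof}
We work on $r \ge 1$ and rescale at the end. The parameters
$\delta, \epsilon \in (0,1)$ and $\sigma_0 \ge 1$ are chosen first, then
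$\ell_* > 0$, and finally $R \ge 2$. Put
\begin{equation} \label{profiles}
b = \delta r^{3/4}, \qquad
\sigma = \sigma_0 \left( r^{-1/4} + R^{-1/4} \right), \qquad
\ell = \ell_* \left( 1 + \epsilon r^{-1/8} \right).
\end{equation}
Let $g_B = dr^2 + b^2 g_D$ and $f = bz$, so that
$g_B + f^2 d\phi^2 = dr^2 + b^2 g_{S^d}$. Define $F$ and $q$ by (\ref{F})
with $\eta = \frac78$, and consider the metric (\ref{screw}). We have
\begin{equation} \label{sigma}
- \frac14 \le \frac{r \sigma^\prime}{\sigma} \le 0, \qquad
0 \le \frac{r^2 \sigma^{\prime \prime}}{\sigma} \le \frac{5}{16}, \qquad
\frac{r \partial_r F}{F}
= \frac34 q + (1-q) \frac{r \sigma^\prime}{\sigma}
\in \left[ - \frac14, \frac34 \right].
\end{equation}

We first take $\theta$ to be constant. In this paragraph the implied
constants depend only on $d$. The tensors
\begin{equation}
T_f = \Ric_B - \frac{\Hess f}{f}, \qquad
T_\sigma = \Ric_B - \frac{\Hess \sigma}{\sigma}
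\end{equation}
are diagonal for the splitting $TB = \R \partial_r \oplus TD$. For $T_f$
this is because it is the restriction of the Ricci tensor of
$dr^2 + b^2 g_{S^d}$. Their radial eigenvalues are
\begin{equation} \label{radial}
\frac{3d}{16 r^2} \qquad \text{and} \qquad
\frac{3(d-1)}{16r^2} - \frac{\sigma^{\prime \prime}}{\sigma}
\ge \frac{1}{16 r^2}.
\end{equation}
Their eigenvalues on $TD$ are $(d-1) b^{-2} + O(r^{-2})$ and
$(d-2) b^{-2} + O(r^{-2})$. Also,
\begin{equation}
- \frac{\triangle f}{f} = \frac{d-1}{b^2} + O(r^{-2}), \qquad
\frac{\triangle \sigma}{\sigma} = O(r^{-2}).
\end{equation}
Now $b^{-2} \ge \delta^{-2} r^{-2}$ and $q \ge \frac18$. So for small
$\delta$, equation (\ref{concave}) gives
\begin{equation}
\Ric_B - \frac{\Hess F}{F} \ge q T_f + (1-q) T_\sigma
\ge \frac{g_B}{16 r^2}, \qquad
- \frac{\triangle F}{F} \ge \frac{1}{r^2}.
\end{equation}
Fix such a $\delta$ with $\delta < h \lambda$. The terms involving $\ell$ in
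the first two lines of (\ref{ricci}) are $O(\epsilon r^{-2})$. Thus we can
fix $\epsilon < \frac{1}{20}$, depending only on $d$, so that
\begin{equation} \label{est1}
\Ric \big|_{TB} \ge \frac{g_B}{32 r^2}, \qquad
\Ric(e_\phi, e_\phi) \ge \frac{1}{2r^2}.
\end{equation}
For the remaining direction, (\ref{sigma}) and $d \ge 3$ give
$\frac34 (d-1) + r F^{-1} \partial_r F \ge \frac54$. Since $\ell^\prime < 0$,
it follows that
\begin{equation} \label{est2}
\Ric(e_t, e_t) \ge
- \frac{1}{\ell} \left( \ell^{\prime \prime} + \frac{5}{4r} \ell^\prime \right)
= \frac{\epsilon \ell_*}{64 \, \ell} \, r^{-17/8}
\ge \frac{\epsilon}{128} \, r^{-17/8}.
\end{equation}

We next arrange for the sphere at $r=1$ to be round. The estimates
(\ref{est1}) and (\ref{est2}) also hold with $F$ replaced by $f$, which
corresponds to $q=1$. In (\ref{F}), replace $\sigma^{-2}$ by
$(1 - \chi(r)) \sigma^{-2}$. This only changes the metric on
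$1 \le r \le 2$. As $\sigma_0 \rightarrow \infty$, the metric there converges
smoothly, uniformly in $R$, to the one with $F = f$. Fix $\sigma_0$ so large
that $\Ric > 0$ there. The values of $\ell_*$ and of the constant $\theta$
play no role in this choice, as they do not affect the local geometry.

At $r=1$ the sphere is now round of radius $\delta$, with $A = \frac34$ and
$\kappa = - \frac{\epsilon}{8(1+\epsilon)}$. Choose $\ell_*$ so that
$\ell(1) = \delta \ell_0/h$. If $\theta = \theta_0$ near $r=1$ then
multiplying all lengths by $h/\delta$ gives part (a), with
\begin{equation}
\mu = \frac{\delta \epsilon}{8(1+\epsilon) h}.
\end{equation}

We now put $\theta = \theta_0 \, \chi(r/R)$. From here on, the implied
constants can depend on all of the parameters except $R$. On
$R \le r \le 2R$, the meridians are short:
\begin{equation} \label{short}
F \le \sigma^{7/8} f^{1/8}
= O \left( R^{-7/32} R^{3/32} \right) = O(R^{-1/8}).
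\end{equation}
Hence $|\omega|^2 = O(R^{-18/8})$, which for large $R$ is negligible in
comparison with (\ref{est1}) and (\ref{est2}). By (\ref{sigma}) and
(\ref{short}), the off-diagonal term is
\begin{equation}
\Ric(e_\phi, e_t) = - \frac{F}{2\ell} \left( \theta^{\prime \prime} +
\left( (d-1) \frac{b^\prime}{b} + 3 \, \frac{\partial_r F}{F}
- \frac{\ell^\prime}{\ell} \right) \theta^\prime \right) = O(R^{-17/8}).
\end{equation}
Its square is $O(R^{-34/8})$, whereas
$\Ric(e_\phi, e_\phi) \Ric(e_t, e_t)$ is at least a positive constant times
$R^{-33/8}$. Therefore $\Ric > 0$ for all large $R$.

We stop at $r_1 = 7^4 R$, where $\theta = 0$ and
$r \sigma^\prime/\sigma = - \frac{1}{32}$. The boundary metric is a product,
whose sphere factor is $b^2 \gamma_{7/8, K}$ with $K = b^2/\sigma^2$. By
(\ref{gammaricci}), the Ricci curvature of this factor is at least
$(d-1)/(8b^2) \ge (d-1)/(8 r_1^2)$. By (\ref{profiles}) and (\ref{sigma}),
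\begin{equation}
r_1 A \ge \frac{3}{32} - \frac{1}{32} = \frac{1}{16}, \qquad
r_1 \kappa \ge - \frac{\epsilon}{8}.
\end{equation}
After all lengths are divided by $16 r_1$, these bounds imply
(\ref{admissible}). The width goes to infinity with $R$.
\end{proof}

The last lemma makes $\kappa$ negligible on the scale of the cross-section,
while keeping a definite lower bound for $A$ on that scale.

\begin{lemma} \label{dilute}
Let $g$ be a metric on $S^d$, $d \ge 3$, with $\Ric(g) \ge (d-1) g$. Given
$\ell_0 > 0$, put
\begin{equation}
b(r) = \frac{r + \sqrt{r}}{2}, \qquad
\ell(r) = \frac{\ell_0}{5} \left( 4 + r^{-1/2} \right).
\end{equation}
Then $dr^2 + b^2 g + \ell^2 dt^2$ has $\Ric > 0$ for $r \ge 1$. The slice
$r=1$ has the metric $g + \ell_0^2 dt^2$, with $A = \frac34$ and
$\kappa = - \frac{1}{10}$. Every slice has $bA > \frac12$, and
$b \kappa \rightarrow 0$ as $r \rightarrow \infty$.
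\end{lemma}
\begin{proof}
We have $b \le r$, $\frac12 < b^\prime \le \frac34$,
$b^{\prime \prime} = - \frac18 r^{-3/2}$ and $r b^\prime/b \ge \frac34$. The
Ricci tensor is block diagonal. Its radial entry is
\begin{equation}
- d \, \frac{b^{\prime \prime}}{b} - \frac{\ell^{\prime \prime}}{\ell}
\ge \left( \frac{d}{8} - \frac{3}{16} \right) r^{-5/2} > 0.
\end{equation}
On $TS^d$ it is at least
\begin{equation}
(d-1) \frac{1 - (b^\prime)^2}{b^2} - \frac{b^{\prime \prime}}{b}
- \frac{b^\prime \ell^\prime}{b \ell},
\end{equation}
a sum of three positive terms. Along the circle it is
\begin{equation}
- \frac{\ell^{\prime \prime}}{\ell} - d \, \frac{b^\prime \ell^\prime}{b \ell}
\ge \frac{\ell_0}{5 \ell} \left( \frac{3d}{8} - \frac34 \right) r^{-5/2} > 0.
\end{equation}
The other statements follow from $A = b^\prime/b$ and
$\kappa = \ell^\prime/\ell$.
\end{proof}

\section{Proof of Theorem \ref{thm4}} \label{sect5}

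In dimension four we alternate Corollary \ref{root} with Proposition
\ref{untwist4}, keeping the outer boundary strictly convex throughout.

\begin{proposition} \label{step4}
Let $V$ be a compact $4$-manifold with $\Ric > 0$, whose boundary is the
Riemannian product of a round $S^2$ and a circle, and has $S > 0$. Let $W$
be the cobordism of Section \ref{sect3} with $d=m=2$. Then
\begin{equation} \label{Vprime}
V^\prime = V \cup W \cup \left( [0,1] \times S^d \times S^1 \right)
\end{equation}
has a metric with the same properties. On $V$, it agrees with the given
metric outside of an arbitrarily small neighborhood of $\partial V$. The
distance from $V$ to $\partial V^\prime$ can be made arbitrarily large.
\end{proposition}
\begin{proof}
Write the boundary metric as $g + \ell^2 dt^2$, and choose $a > 0$ with
$S > a$ on $\partial V$. Take $N$ from Proposition \ref{block} for these $g$
and $a$. Apply Corollary \ref{root} with $\mu = a$ and the positive sign.
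The inner boundary of $W$ has $S < a$, so Lemma \ref{glue} attaches $W$ to
$V$.

The outer boundary of $W$ has the metric $G(h, \ell^\prime, \pi)$, and
$S > \lambda$ there for some $\lambda > 0$. Use Lemma \ref{glue} again to
attach the cylinder of Proposition \ref{untwist4}, taken as wide as desired.
\end{proof}

To start the induction, put on $M_0 = B^2 \times S^2$ the metric
\begin{equation} \label{start}
dr^2 + (2 \pi \sin r)^2 dt^2 + (1 + \epsilon r^2)^2 g_{S^2}, \qquad
0 \le r \le 1.
\end{equation}
When $\epsilon = 0$, this is the product of a spherical cap and a round
sphere. So for small $\epsilon > 0$ it has $\Ric > 0$, and its boundary has
$S > 0$.

Define $M_{j+1} = M_j^\prime$ by Proposition \ref{step4}, and let $M$ be the
union of the $M_j$'s. At each stage, choose the cylinder wide enough, and
the next smoothing close enough to the boundary, that
$M_{j+1} - M_j$ contains a separating collar of width one which is never
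changed again. The metrics stabilize on compact sets. They define a smooth
metric on $M$ with $\Ric > 0$. A path that leaves every compact set crosses
infinitely many of the collars, so the metric is complete.

Let $c_j \in \pi_1(M_j)$ be the class of the circle factor of
$\partial M_j$. By van Kampen's theorem and the description of $\pi_1(W)$ in
Section \ref{sect3}, the group $\pi_1(M_{j+1})$ is obtained from
$\pi_1(M_j)$ by adding the generator $c_{j+1}$ and the relation
$c_{j+1}^2 = c_j$. As $M_0$ is simply connected, induction shows that
$\pi_1(M_j)$ is cyclic of order $2^j$, generated by $c_j$. Thus
\begin{equation}
\pi_1(M) = \varinjlim \pi_1(M_j) \cong
\bigcup_{j \ge 0} \left( 2^{-j} \Z \right)/\Z = \Z[\tfrac12]/\Z.
\end{equation}
This proves Theorem \ref{thm4}. The group is an infinite abelian torsion
group, so it is not finitely generated.

\section{Proof of Theorem \ref{thm5}} \label{sect6}

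Put $d = n-2 \ge 3$. We argue as in Section \ref{sect5}, with admissible
boundaries in place of convex ones. Since $\kappa$ can now be negative, the
order in which the pieces are chosen needs more care.

\begin{proposition} \label{step5}
Let $V$ be a compact $n$-manifold with $\Ric > 0$ and admissible boundary.
Given $m \ge 2$, let $W$ be the corresponding cobordism of Section
\ref{sect3}, and define $V^\prime$ by (\ref{Vprime}). Then $V^\prime$ has a
metric with $\Ric > 0$ and admissible boundary. On $V$, it agrees with the
given metric outside of an arbitrarily small neighborhood of $\partial V$.
The distance from $V$ to $\partial V^\prime$ can be made arbitrarily large.
\end{proposition}
\begin{proof}
The statement is scale invariant, so we may rescale freely. Suppose that
$\partial V$ has the metric $g + \ell_0^2 dt^2$ and satisfies
(\ref{admissible}).

Take $N$ from Proposition \ref{block} for this $g$ and $a = \frac12$. Let
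$h$ be the radius of its outer boundary, and choose $\lambda > 0$ with
$S > \lambda$ there. Let $\mu$ be the constant that Proposition
\ref{untwist5} assigns to $h$ and $\lambda$. Apply Corollary \ref{root} with
this $\mu$ and the negative sign, leaving the length of the inner circle
unspecified for the moment. By compactness and Corollary \ref{root}(c),
there is some $\mu^\prime > 0$, independent of that length, so that
\begin{equation} \label{kappaW}
- \mu < \kappa < - \mu^\prime \qquad \text{on } \partial W.
\end{equation}

By (\ref{admissible}) and Lemma \ref{glue}, we can attach to $V$ the region
$1 \le r \le r_2$ of the metric in Lemma \ref{dilute}. Choose $r_2$ so large
that $b \kappa > - \mu^\prime$ at $r_2$, and divide all lengths in the
enlarged $V$ by $b(r_2)$. Its boundary metric is now $g + \ell_1^2 dt^2$ for
some $\ell_1$, with $A > \frac12$ and $\kappa > - \mu^\prime$.

Give the inner circle of $W$ the length $\ell_1$. The inner boundary of $W$
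has $A < \frac12$ and $\kappa < - \mu^\prime$, so Lemma \ref{glue} attaches
$W$. The outer boundary of $W$ has the metric $G(h, \ell^\prime, 2\pi/m)$,
with $A > \lambda$ and $\kappa > - \mu$. So Lemma \ref{glue} also attaches
the cylinder that Proposition \ref{untwist5} provides for this boundary
metric. The outer boundary of the cylinder is admissible, and its width can
be taken as large as desired.
\end{proof}

Suppose first that $\Gamma \subset \Q$. After multiplying by a rational
number, we can assume that $1 \in \Gamma$. Every finitely generated subgroup
of $\Q$ is cyclic, and $\Gamma$ is not finitely generated. Hence there are
integers $m_j \ge 2$ with
\begin{equation} \label{Gamma}
\Gamma = \bigcup_{j \ge 0} \frac{1}{m_1 \cdots m_j} \, \Z.
\end{equation}
On $M_0 = B^{d+1} \times S^1$, take the metric
\begin{equation}
dr^2 + \sin^2 r \; g_{S^d} + (1 + \epsilon \cos r)^2 dt^2, \qquad
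0 \le r \le \frac12.
\end{equation}
Since $\triangle \cos r < 0$ on the spherical cap, it has $\Ric > 0$ for
small $\epsilon > 0$. When the boundary sphere is scaled to have radius one,
we have $A = \cos \frac12 > \frac34$ and $\kappa = O(\epsilon)$. So the
boundary is admissible.

Construct $M_j$ from $M_{j-1}$ by Proposition \ref{step5}, with $m = m_j$.
As in Section \ref{sect5}, the union $M$ has a complete metric with
$\Ric > 0$. Each $\pi_1(M_j)$ is infinite cyclic, and its generator $c_j$
satisfies $c_j^{m_j} = c_{j-1}$. Hence $\pi_1(M) \cong \Gamma$.

We now identify the universal cover. In our coordinates on the boundaries
$S^d \times S^1$, all of the gluing maps are linear on each sphere, so they
extend over $B^{d+1} \times S^1$. Filling the inner boundary of $W$ with
$B^{d+1} \times S^1$ gives the mapping torus of the rotation $\rho$ of a
ball. The map following (\ref{G}) identifies this again with
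$B^{d+1} \times S^1$. By induction, each $M_j$ is diffeomorphic to
$B^{d+1} \times S^1$.

Fix a point of the universal cover $\widetilde{M}$ lying over the interior
of $M_0$. Let $U_j$ be the component, containing this point, of the preimage
of the interior of $M_j$. Since $\pi_1(M_j)$ injects into $\pi_1(M)$, the set
$U_j$ is diffeomorphic to $\R^n$. The $U_j$'s increase and exhaust
$\widetilde{M}$. The Brown-Stallings theorem says that a smooth manifold is
diffeomorphic to $\R^n$ if each of its compact subsets lies in an open set
diffeomorphic to $\R^n$ \cite{Brown (1961),Milnor (1964)}. Thus
$\widetilde{M}$ is diffeomorphic to $\R^n$.

Finally, suppose that $\Gamma \subset \Q/\Z$. Its preimage in $\Q$ has the
form (\ref{Gamma}). Start instead from $M_0 = B^2 \times S^d$, with the
metric (\ref{start}) and $S^d$ in place of $S^2$. Its boundary has
$\kappa > 0$. After scaling so that $A = 1$, the boundary sphere has radius
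$2\epsilon$, so the boundary is admissible for small $\epsilon$. The same
induction now makes $\pi_1(M_j)$ cyclic of order $m_1 \cdots m_j$, and gives
$\pi_1(M) \cong \Gamma$. This proves Theorem \ref{thm5}.

Corollary \ref{cor} follows from Theorems \ref{thm4} and \ref{thm5},
together with the results in dimensions two and three that were recalled in
the introduction.

\begin{remark}
Our method does not extend Theorem \ref{thm5} to $n=4$, for two reasons.
When $d=2$, the axis that carries the holes in Proposition \ref{block} is a
line, so we can only take $m=2$. In addition, (\ref{radial}) and
(\ref{est2}) need $d \ge 3$. We do not know whether $\Q/\Z$ or
$\Z[\frac12]$ is the fundamental group of a complete $4$-manifold with
nonnegative Ricci curvature.
\end{remark}

\begin{thebibliography}{10}

\bibitem{Anderson (1990)} M. Anderson,
``On the topology of complete manifolds of nonnegative Ricci curvature'',
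Topology 29, p. 41-55 (1990)

\bibitem{Brown (1961)} M. Brown,
``The monotone union of open $n$-cells is an open $n$-cell'',
Proc. Amer. Math. Soc. 12, p. 812-814 (1961)

\bibitem{BNS (2025)} E. Bru\`e, A. Naber and D. Semola,
``Fundamental groups and the Milnor conjecture'',
Ann. of Math. 201, p. 225-289 (2025)

\bibitem{BNS (2023)} E. Bru\`e, A. Naber and D. Semola,
``Six dimensional counterexample to the Milnor conjecture'',
https://arxiv.org/abs/2311.12155 (2023)

\bibitem{Cohn-Vossen (1935)} S. Cohn-Vossen,
``K\"urzeste Wege und Totalkr\"ummung auf Fl\"achen'',
Compositio Math. 2, p. 69-133 (1935)

\bibitem{Colding-Naber (2013)} T. Colding and A. Naber,
``Characterization of tangent cones of noncollapsed limits with lower Ricci
bounds and applications'', Geom. Funct. Anal. 23, p. 134-148 (2013)

\bibitem{Huang-Huang (2025)} H. Huang and X.-T. Huang,
``Nonnegative Ricci curvature, Euclidean volume growth, and the fundamental
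groups of open $4$-manifolds'', preprint (2025)

\bibitem{Li-Sun (2024)} M. Li and S. Sun,
``On conical asymptotically flat manifolds'',
https://arxiv.org/abs/2410.11168 (2024)

\bibitem{Li (1986)} P. Li,
``Large time behavior of the heat equation on complete manifolds with
non-negative Ricci curvature'', Ann. of Math. 124, p. 1-21 (1986)

\bibitem{Liu (2013)} G. Liu,
``$3$-manifolds with nonnegative Ricci curvature'',
Invent. Math. 193, p. 367-375 (2013)

\bibitem{Lott (2024)} J. Lott,
``On $3$-manifolds with pointwise pinched nonnegative Ricci curvature'',
https://arxiv.org/abs/1908.04715 (2019, revised 2023)

\bibitem{Milnor (1964)} J. Milnor,
``Differential topology'', in \underline{Lectures on Modern Mathematics II},
Wiley, New York, p. 165-183 (1964)

\bibitem{Milnor (1968)} J. Milnor,
``A note on curvature and fundamental group'',
J. Diff. Geom. 2, p. 1-7 (1968)

\bibitem{Nabonnand (1980)} P. Nabonnand,
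``Sur les vari\'et\'es riemanniennes compl\`etes \`a courbure de Ricci
positive'', C. R. Acad. Sci. Paris 291, p. 591-593 (1980)

\bibitem{Nash (1979)} J. C. Nash,
``Positive Ricci curvature on fibre bundles'',
J. Diff. Geom. 14, p. 241-254 (1979)

\bibitem{Pan (2020)} J. Pan,
``A proof of Milnor conjecture in dimension 3'',
J. Reine Angew. Math. 758, p. 253-260 (2020)

\bibitem{Perelman (1997)} G. Perelman,
``Construction of manifolds of positive Ricci curvature with big volume and
large Betti numbers'', in \underline{Comparison Geometry}, MSRI Publ. 30,
Cambridge Univ. Press, Cambridge, p. 157-163 (1997)

\bibitem{Schoen-Yau (1982)} R. Schoen and S.-T. Yau,
``Complete three dimensional manifolds with positive Ricci curvature and
scalar curvature'', in \underline{Seminar on Differential Geometry},
Princeton University Press, Princeton, p. 209-228 (1982)

\bibitem{Shen-Sormani (2008)} Z. Shen and C. Sormani,
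``The topology of open manifolds with nonnegative Ricci curvature'',
Commun. Math. Anal., Conference 1, p. 20-34 (2008)

\bibitem{Sormani (2000)} C. Sormani,
``Nonnegative Ricci curvature, small linear diameter growth and finite
generation of fundamental groups'', J. Diff. Geom. 54, p. 547-559 (2000)

\bibitem{Wilking (2000)} B. Wilking,
``On fundamental groups of manifolds of nonnegative curvature'',
Diff. Geom. Appl. 13, p. 129-165 (2000)

\end{thebibliography}
\end{document}
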